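\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\title{Counting triangulations of fixed topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The number of triangulated 3--manifolds with $N$ tetrahedra grows like a power of $N!$, and the known upper bounds for the 3--sphere are powers of $N!$ too. We prove that this factorial growth disappears when the topology is fixed: every closed 3--manifold has $N^{o(N)}$ triangulations with $N$ tetrahedra. The bound still holds after summing over all manifolds whose first Betti number modulo 2 and simplicial volume are $o(N)$. The proof reads a localized Ricci flow backwards, as a construction of the dual graph in which almost every move is local.
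\end{abstract}

\section{Introduction}

Gluing $N$ triangles produces a factorial number of surfaces. Only exponentially many of them are spheres, as is known since Tutte, and the same holds at any fixed genus. The factorial growth of maps is thus entirely due to their topology.

Whether this remains true in three dimensions is a basic question of random geometry. Ambj{\o}rn, Durhuus and Jonsson \cite{ADJ} and Gromov \cite{GromovQ} asked if the number of triangulations of the 3--sphere with $N$ tetrahedra is exponentially bounded. For colored triangulations, one usually avoids the difficulty by fixing a combinatorial substitute for the genus. Triangulations of fixed Gurau degree are classified in \cite{GS}. The gluings of octahedra with the most edges are enumerated by Bonzom and Lionni \cite{BL}, and other building blocks are treated in \cite{Bonzom}. Those extremal families consist of very special, tree--like spheres.

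Exponential bounds are known under additional hypotheses, such as local constructibility \cite{DJ,BZ} or bounded geometry in a space form \cite{AB}. For all spheres, the known bounds have the form $N^{cN}$ with $c>0$. In the colored setting, Rivasseau \cite{Riv} obtained $c=1/3$ and Chapuy and Perarnau \cite{CP} obtained $c=1/6$, up to exponential factors. The latter is the true exponent for all 3--manifolds together, so it does not tell spheres from other manifolds. We refer to \cite{DP} for the current state of the problem.

Here we show that \emph{the exponent is zero for every fixed topology}:
\begin{equation}\label{eq:main}
\#\{\text{triangulations of $M$ with $N$ tetrahedra}\}\le N^{o(N)}
\end{equation}
for every closed 3--manifold $M$. Theorem \ref{thm:main} gives the same bound for all manifolds with $b_1(M;\mathbb Z_2)+\|M\|=o(N)$ together, where $\|M\|$ is the simplicial volume. This falls short of an exponential bound, and our argument gives no explicit rate.

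A triangulation defines a metric of volume $O(N)$. The normalized Ricci flow consumes this volume wherever the metric is not hyperbolic. Read backwards, it should therefore build the dual graph with $O(N)$ local moves, and such constructions have short codes by an idea of Sleator, Tarjan and Thurston \cite{STT}.

Three things go wrong. First, the flow may last very long, and it slowly distorts the hyperbolic regions without consuming their volume. We therefore stop it at a time which depends on the point. Second, collapsed regions may reopen and connect distant places, so we cut them off after each step. Third, the same can happen through long cusps. We close those with orbifold singularities, which we remove again when the process gets stuck.

The analytic input is Perelman's work \cite{Per}, extended to orbifolds by Kleiner and Lott \cite{KLorb}, together with Gromov's $\mu$--bubbles \cite{GromovFour}. The use of volume at scalar curvature $-6$ as a complexity goes back to Anderson \cite{And}. Cutting, correcting conformally and then flowing is a scheme due to Agol, Storm and Thurston \cite{AST}.

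Section \ref{sec:graphs} introduces constructions of graphs and counts them. Section \ref{sec:top} defines our orbifolds and describes their behavior under cutting. The flow is localized in Section \ref{sec:flow} and its thin part is studied in Section \ref{sec:thin}. Those operations are combined in Section \ref{sec:round}, and the main theorem follows in Section \ref{sec:enum}.

\section{Constructions of graphs}\label{sec:graphs}

A triangulation is a gluing of tetrahedra along their triangles which forms a closed connected manifold, taken up to isomorphism. This includes simplicial and colored triangulations. It is determined by its dual graph up to $C^N$ choices. Throughout, $c$ and $C$ denote positive universal constants, unless a dependence is indicated.

\begin{definition}
A \emph{construction} starts from a single vertex. A \emph{local move} attaches a leaf, adds an edge between two neighbors of a vertex, or deletes an edge or an isolated vertex. A \emph{long move} adds an arbitrary edge. A \emph{join} merges two separate constructions by adding an arbitrary edge between their results. The length of a construction is its number of moves and joins.
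\end{definition}

\begin{lemma}\label{lem:count}
At most $C(q,\varepsilon)^n\,n^{2k+\varepsilon n}$ graphs have a construction of length at most $n$, with at most $k$ long moves, in which degrees never exceed $q$.
\end{lemma}

{\bf Proof.} We adapt \cite{STT}. At most $\varepsilon n/2$ joins merge two constructions of lengths larger than $2/\varepsilon$. Treat them as long moves, with their starting vertices present from the beginning. Any other join attaches a graph of bounded size at one vertex, and we treat it as a new type of local move.

Order the edges at each vertex by age, and label each vertex by the next move in which it takes part. For a long move, the label is a serial number. For a local move, it gives the type, the role of the vertex, and the edges leading to the adjacent participants.

If the labels of two neighbors both designate their common edge, then they describe the same move, since each of the two moves involves both vertices. A decoder can thus recognize the moves which are next for all their participants, and there always is one. It performs the first of them and reads new labels for the vertices involved. This code has $O(n)$ bits, plus two serial numbers per long move. \qed

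\medskip
All graphs below have bounded degree, and the next operations keep degrees bounded.

\begin{lemma}\label{lem:tools}
\begin{enumerate}
\item Suppose that $X$ and $X'$ coincide outside $n$ vertices. Map the other vertices and edges of $X$ to vertices and paths of $X'$, of total length $O(n)$, using each vertex of $X'$ a bounded number of times. Then $O(n)$ local moves turn $X'$ into $X$.
\item Let $f,f'$ be Lipschitz maps with bounded fibers from a connected graph $Y$ to $X$. If one of the edges $f(y)f'(y)$ is present, then $O(|Y|)$ local moves add all of them.
\item A connected ribbon graph with $n$ edges and Euler genus $g$ has a construction of length $O(n)$ with $g$ long moves.
\end{enumerate}
\end{lemma}

{\bf Proof.} The ends of a path of length $\ell$ can be connected with $O(\ell)$ local moves, by sliding an edge along it. For 1, attach the new vertices as leaves, add the new edges this way and delete the rest. For 2, follow a spanning tree of $Y$. For 3, take a spanning tree and a disjoint spanning tree of the dual. Build the former and add the $g$ leftover edges. Then add the edges of the dual tree starting from its leaves, so that each closes a face whose other edges are present. \qed

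\medskip
The \emph{net graph} of a Riemannian space has a maximal 1--separated set as its vertices, and an edge between points at distance at most 3. Under bounded geometry, part 1 shows that a bounded distortion of a region costs a number of local moves proportional to the volume of its unit neighborhood.

\section{Topology}\label{sec:top}

Fix a large odd integer $m$. Homology is taken modulo 2. For a compact 3--manifold $Y$, let $b(Y)$ be the dimension of $H_1(Y)/H_1(\partial Y)$. This quantity is superadditive over disjoint submanifolds. We write $|O|$ for the space underlying an orbifold $O$. For $U\subset|O|$, let $\gamma(U)$ be the dimension of the space of classes in $H^1(|O|)$ which vanish outside $U$.

Let $O$ be a closed connected orientable 3--orbifold whose singular locus is a link of order $m$, possibly empty. Each boundary torus of the exterior of this link carries a slope $\alpha$, which bounds a disc meeting the link once.

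\begin{definition}
We say that $O$ is \emph{admissible} if no slope $\alpha$ bounds a disc in the exterior, and a slope $\mu$, the \emph{meridian}, has been chosen on each torus. The Dehn filling along the meridians is denoted $M(O)$. A component of the link is \emph{twisted} if $\alpha\ne\mu$ modulo 2. We set
\[
\beta(O)=3\,b(M(O))+\#\{\text{twisted components}\}.
\]
\end{definition}

Notice that $b(|O|)\le\beta(O)$. The condition on $\alpha$ means that $O$ has no bad 2--suborbifold, so that it is finitely covered by a manifold \cite{BLP,KLorb}. A \emph{spindle} is a sphere with two cone points. Spheres and spindles are capped with $B^3$ and $B^3/\mathbb Z_m$, and tori with solid tori with singular cores.

\begin{proposition}\label{prop:top}
Cut an admissible $O$ along disjoint spheres, spindles and tori, and keep $p$ of the pieces. Let $\Gamma=\gamma(U)$, where $U$ is a neighborhood of the cuts and of the other pieces. Each torus has a non--zero class modulo 2 such that, if it is capped along any slope in this class with at most one exception, the kept pieces become admissible orbifolds $O_j$ with
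\[
\Gamma+\sum_j\beta(O_j)\le\beta(O)+C(p-1)_+,\qquad \sum_j\|M(O_j)\|\le\|M(O)\|.
\]
\end{proposition}

{\bf Proof.} We first consider a torus $T$ in $M=M(O)$.
\begin{itemize}
\item If $T$ separates $M$ into $Y$ and $Z$, they have Dehn fillings of total simplicial volume at most $\|M\|$. The slope for $Y$ can be taken null--homologous in $Z$, and that filling then has $b=b(M)-b(Z)$.
\item Otherwise, $M\setminus T$ has a filling of simplicial volume at most $\|M\|$ with $b\le b(M)-1$.
\end{itemize}
Indeed, if $T$ is incompressible the slopes may be chosen freely, as simplicial volume is additive along $T$ and does not increase under filling \cite{GromovVol,Thurston}. If $T$ compresses, the side containing the disc has a solid torus summand. It may be filled along any slope, and we take a dual one in the non--separating case. The other side is filled along the boundary of the disc.

We now cut $O$ along a single surface. We claim that a non--separating cut lowers $\beta$, and that a separating cut with sides $U_1,U_2$ gives
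\begin{equation}\label{eq:sep}
\beta(O_1)\le\beta(O)-b(U_2),\qquad \beta(O_1)+\beta(O_2)\le\beta(O)+8 .
\end{equation}
The second inequality holds because each side has one new filling and one new component at most. The other claims are clear for spheres. For tori, use the above fillings as meridians and take $\alpha=\mu$ modulo 2. In the separating case, $b(U_2)-b(Z)$ is at most the number of twisted components in $U_2$.

A spindle meets the exterior in an annulus of slope $\alpha$. Let $Z_0\subset M$ be a neighborhood of this annulus and of the adjacent filling tori. We define the new meridians by cutting $M$ along $\partial Z_0$. There are three cases.
\begin{itemize}
\item The annulus connects two components, which then merge. If neither is twisted, $b(Z_0)=1$ and $b(M)$ drops. If exactly one is, $\alpha$ is null in $Z_0$ and the new component is untwisted. If both are, one twisted component at least is lost.
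\item It connects a component to itself and does not separate. Then either $Z_0$ contains a Klein bottle, or it has two boundary tori which do not separate $M$. Hence $b(M)$ drops, which outweighs the new twisted components.
\item It separates, so that $M=Y_1\cup Y_2\cup V$ with $V$ the filling torus. Let $t=1$ if $V$ is twisted, $a=1$ if $\alpha$ is null in $Y_2$, and $t,a=0$ otherwise. For $Z=Y_2\cup V$, Mayer--Vietoris gives $b(Z)=b(Y_2)+a(1-t)$. The new component of $O_1$ is untwisted unless $t=1$ and $a=0$. If $Y_2$ contains $k$ twisted components, then $\beta(O)-\beta(O_1)\ge3b(Z)+k+ta\ge b(Y_2)+a+k\ge b(U_2)$.
\end{itemize}

In general, we may assume that each surface borders a kept piece. Make $j$ non--separating cuts, until the other surfaces form a tree. Then $\Gamma$ is at most $j$ plus the sum of $b$ over the discarded pieces. Remove the discarded leaves using the first inequality in \eqref{eq:sep}. At most $2(p-1)$ cuts remain, for which we use the second one and $b\le\beta$. If $p=0$, we simply have $\Gamma=b(|O|)\le\beta(O)$.

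Finally, cutting creates no disc for an old slope $\alpha$, and at most one slope on a new torus bounds a disc. \qed

\section{The flow}\label{sec:flow}

\subsection{Perelman's estimates}

Let $R$ be the scalar curvature, $E=\operatorname{Ric}+2g$ and $s=\operatorname{tr}E=R+6$. The metric is hyperbolic where $E=0$. The normalized Ricci flow satisfies
\begin{equation}\label{eq:flow}
\partial_tg=-2E,\qquad \partial_t\,d\mathrm{vol}=-s\,d\mathrm{vol},\qquad (\partial_t-\Delta)s=2|E|^2-4s .
\end{equation}
It preserves $s\ge0$, and then volume decreases pointwise. A metric has \emph{$K$--bounded geometry} if $|\mathrm{Rm}|\le K$ and unit balls have volume at least $1/K$.

\begin{proposition}\label{prop:per}
Given $m$, $\tau>0$ and $w>0$, there is a function $K_w(d)$ with the following property. For all $K,D$, an admissible orbifold with $K$--bounded geometry and $s\ge0$ has a flow with surgery on $[0,\tau]$, ending at $O_\tau$, such that:
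\begin{enumerate}
\item We have $s\ge0$. Points of large curvature have canonical neighborhoods and the others have bounded geometry. Surgeries cut along spheres or spindles, and each removes a definite volume. The geometry of $O_\tau$ is bounded. These constants depend on $m,\tau,w,K,D$.
\item There are a closed \emph{thick set} $\cT\subset O_\tau$ and a 1--Lipschitz function $\rho\le1/2$, bounded below as in 1. Sectional curvatures on $B(x,\rho(x))$ are at least $-\rho(x)^{-2}$, and this ball has volume at most $Cw\rho(x)^3$ if $x\notin\cT$. Where the metric is close to hyperbolic, $\cT$ is given by $\Vol B(x,1/2)\ge w/8$.
\item Within distance $d\le D$ of $\cT$, the geometry is $K_w(d)$--bounded, with derivatives. Away from surgery caps, this extends backwards for a time $1/K_w(d)$.
\end{enumerate}
\end{proposition}

This collects known results; the important point is that $K_w$ does not depend on $K$. Part 1 is the construction of the flow \cite[\S\S4--5]{Per}, \cite[\S7]{KLorb}. Rescale the initial metric so that it is normalized and $\tau$ becomes a very large time. Let $\rho$ be the largest radius with the stated curvature bound, and call $x$ thick if its ball has volume at least $w\rho^3$.

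By \cite[6.8, 7.3]{Per}, thick points have parabolic neighborhoods of definite size and bounded curvature. By \cite[6.3]{Per}, the flow is non--collapsed within distance $d$ of them, and has canonical neighborhoods there above a curvature depending only on $d,w,\tau$. See \cite{KL,Bamler} for details and \cite[\S8]{KLorb} for orbifolds.

We perform a last surgery at time $\tau$ to remove the necks and caps above these thresholds, and above that of part 1 beyond distance $D$. Surgery does not lower the smallest sectional curvature and its caps are positively curved \cite[Ch.~13]{MT}. Part 2 thus persists after dividing $\rho$ by 10.

\subsection{A conformal bound on the volume}

For a compact orbifold whose boundary has outward mean curvature $H$, set
\[
\cY(g,\phi)=-\frac14\int\bigl(8|\nabla\phi|^2+R\phi^2+2\phi^6\bigr)-\frac12\int_\partial H\phi^2 .
\]
This Yamabe functional satisfies $\cY(u^4g,\phi)=\cY(g,u\phi)$. If there is no boundary and $u^4g$ has $R=-6$, its volume is $\cY(g,u)$. The identity $6\phi^2-2\phi^6=4-2(\phi^2-1)^2(\phi^2+2)$ gives, for any function $e\le s$,
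\begin{equation}\label{eq:point}
-\tfrac14(R\phi^2+2\phi^6)\le \mathcal L(e)-\tfrac12(\phi^2-1)^2,\qquad \mathcal L(e)=1-\frac e4+\frac{e^2}{32}.
\end{equation}

\subsection{Stopping the flow}\label{sec:stop}

Let $B\subset O$ be non--empty and let $B_r$ be its $r$--neighborhood at time 0. Assume that outside $B$ the flow is smooth on $[0,\tau]$, with $|E|\le1/10$, and that $s=0$ there at time 0.

Using a partition of unity, choose a function $0<\sigma\le\tau$ which equals $\tau$ on $B_{10}$ and is comparable to $\tau e^{-20\,d(x,B)}$, with local $C^{2,1/2}$ norm $O(\sigma)$. The \emph{stopped metric} is $\hat g(x)=g(x,\sigma(x))$. It lives on $O_\tau$, and we write $\hat s=R(\hat g)+6$.

Let $\zeta$ be a cutoff equal to 0 on $B_2$ and to 1 outside $B_3$. Then $\zeta\hat s\le\hat s$. Let $\Lambda$ be the volume lost by $B_{10}$ during the flow.

\begin{proposition}\label{prop:stop}
If $\tau$ is below a universal constant, then
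\[
\int\mathcal L(\zeta\hat s)\,d\mathrm{vol}_{\hat g}\le\Vol(O)-\Lambda/2 .
\]
Outside $B_2$, the local $C^{1/2}$ norm of $\hat s$ is $O(\sigma^{3/4})$, and $E(\hat g)=E(x,\sigma(x))+O(\sqrt\sigma)$.
\end{proposition}

{\bf Proof.} All local estimates are made in local covers, so their constants are universal.

\emph{Pointwise estimates.} We have $\partial_tE=\Delta_LE-4E$, with $\Delta_L$ the Lichnerowicz Laplacian. Let $\chi$ be a cutoff on a unit ball outside $B$. The Bernstein--Shi computation gives constants $a_j>0$ such that $Q=\sum_{j\le3}a_j\chi^{2j+2}t^{j+1}|\nabla^jE|^2$ satisfies $(\partial_t-\Delta)Q\le C|E|^2$. Comparing with \eqref{eq:flow}, the maximum principle yields
\begin{equation}\label{eq:bern}
t^{j+1}|\nabla^jE|^2\le Cs\qquad(j\le3).
\end{equation}
It also yields $s\le Ct$. In particular $|(\partial_t-\Delta)s|\le C_0s/t$.

Let $s^*(x)$ be the supremum of $s$ on $B(x,\sqrt\sigma)\times[\sigma/2,\sigma]$, with $\sigma=\sigma(x)$. Interior parabolic estimates give $|\nabla s|\le Cs^*/\sqrt\sigma$ at $(x,\sigma)$. They also bound $s^*$ by $C$ times the average of $s$ on $B(x,2\sqrt\sigma)\times[\sigma/4,\sigma]$.

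\emph{The curvature of $\hat g$.} Let $Z$ be the vector field $(E-sg)(\nabla\sigma)$, evaluated at time $\sigma(x)$. Expand $\hat g$ to second order at a point and use $\dv E=\nabla s/2$. One finds
\[
\hat s=s-2\dv_{\hat g}Z+\langle\nabla\sigma,\nabla s\rangle+O(|\nabla\sigma|^2|E|^2),
\]
and
\[
|\dv_{\hat g}Z|\le C\bigl(\sigma|E|+\sigma|\nabla s|+\sigma^2|\nabla^2E|\bigr)\le C\sqrt{\sigma s^*}.
\]
Thus $\hat s=O(\sigma)$, and parabolic scaling gives the H\"older bound. The same expansion and \eqref{eq:bern} give the bound on $E(\hat g)$.

The divergence integrates to zero, since $Z$ is supported where $\zeta=1$. Moreover $\Vol(\hat g)\le\Vol(O)-\Lambda$. With $I=\int\zeta(x)\,s(x,\sigma(x))$, we obtain
\[
\int\mathcal L(\zeta\hat s)\le\Vol(O)-\Lambda-\frac I5+C\sqrt\tau\int_{O\setminus B_9}s^* .
\]
It remains to bound the last integral by $C(I+\Lambda)$.

\emph{Absorbing the error.} Let $\psi$ be a cutoff equal to 0 on $B_4$ and to 1 outside $B_5$. Set $\omega_t=\psi\sigma^{-1}(1+t/\sigma)^{-p}$ and $J=\int_0^\tau\!\int\omega_ts\,dt$. Then $\int_{O\setminus B_9}s^*\le C(p)J$.

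We have $|\Delta\omega_t|\le C(p)(\omega_t+\tau^{-1}1_{B_5\setminus B_4})$. Integrate $(\partial_t-\Delta)s\le C_0s/t$ against the fixed weight $\omega_t$, from time $t/4$ to time $t$. For $\tau$ small in terms of $p$, this gives
\[
\int\omega_t\,s(t)\le2\cdot4^{C_0}\int\omega_t\,s(t/4)+C(p)\Lambda/\tau .
\]
Now $\omega_{4t}\le2^{-p}\omega_t$ where $t\ge\sigma/2$. Integrating over $t$ and fixing $p$ large, we get
\[
J\le\frac J2+C\iint_{t\le\sigma/2}\frac{\psi s}{\sigma}+C\Lambda .
\]
Finally $e^{4t}s$ is a non--negative supersolution of the heat equation. Hence $s(x,\sigma)$ is at least $c$ times the average of $s$ on $B(x,\sqrt\sigma)$, at any time $t\le2\sigma/3$. The double integral is therefore at most $CI$. \qed

\section{The thin part}\label{sec:thin}

Let $U_d\subset O_\tau$ be the set of points at distance more than $d$ from $\cT$. It includes the components which miss $\cT$. We assume that $w$ is small.

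\subsection{Rebuilding it}

\begin{proposition}\label{prop:planar}
Let $d\ge1$ and let $\Omega$ be a domain of bounded geometry containing $O_\tau\setminus U_{d+10}$. The net graph of $O_\tau$ can be obtained from separate constructions of the net graphs of the components of $\Omega$, using $O(\Vol U_{d-1})$ moves and joins. At most $C\gamma(U_d)$ of these moves are long, with $C$ universal.
\end{proposition}

{\bf Proof.} \emph{An embedded graph.} Let $r=a\rho$ with $a$ a small constant, and take a maximal $r$--separated set $S$ in $U_d$. We use a variant of the Gabriel graph. For $p,p'\in S$ at distance at most $20r$, choose a shortest geodesic. Keep it as an edge if each of its points $z$ satisfies
\[
d(z,S\setminus\{p,p'\})\ge d(z,\{p,p'\})+\theta r .
\]
The resulting graph $G$ has universally bounded degree. We only use it away from the boundary of $U_d$.

Suppose that a geodesic is rejected because of $q\in S$, with $z$ closer to $p$. Geodesics do not branch under a lower curvature bound, and this is uniform by compactness. So $d(q,p')\ge d(p,p')-\theta r$ would force $q$ close to $p$. Similarly $d(q,p)\ge d(p,p')-\theta r$ would force $z$ close to the midpoint and $q$ close to $p'$. Both are impossible for $\theta$ small. By induction on the distance, points of $S$ within $10r$ are connected in $G$ by paths of bounded length.

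Edges without a common end stay $c\theta r$ apart, by the defining inequality. Edges with a common end separate uniformly, again by non--branching. Hence $G$ is embedded and remains so in Gromov--Hausdorff limits.

Project a fine triangulation to $G$ using nearest points. Its triangles go to closed walks of length at most a constant $\ell$, which we call \emph{short}. We take $\ell$ so large that each cycle of $G$ differs from its projection by short cycles, and then $a\ll1/\ell$. A cochain of $G$ which vanishes on short cycles, and is supported away from the boundary, thus extends to a class counted by $\gamma(U_d)$.

\emph{A ribbon structure.} As $w\to0$, the ball of radius $100\ell r$ about a vertex approaches an Alexandrov space of dimension at most 2, with an embedded graph. If the vertex has degree at least 3, the limit is two--dimensional. It is then a surface, possibly with boundary \cite{BGP}, and induces a ribbon structure. Two such limits which are close induce the same structure, by Perelman's stability theorem \cite{Kap}. For $w$ small this makes $G$ a ribbon graph. The twists along bivalent chains longer than $\ell$ are chosen arbitrarily, and components which are cycles are untwisted.

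Let $G'$ be the subgraph induced on the vertices within $100\ell r$ of $U_{d+1}$. Suppose that two short cycles near $G'$ have odd intersection number. In the limit surface, one of them defines a compactly supported class which is non--zero on the other. For $w$ small, this class transfers to the corresponding ball of $O_\tau$. Classes in disjoint balls are independent. Hence, after deleting at most $C\gamma(U_d)$ vertices from $G'$, every short cycle meeting the remaining graph $G''$ is orthogonal to all short cycles.

Let $V$ be spanned by the cycles of $G''$ and the short cycles meeting it. The latter span an isotropic subspace $V_0$. Intersection with an element of $V\cap V_0^\perp$ is a cochain which vanishes on all short cycles. Such cochains have rank at least half that of the intersection form on $V$. Therefore the total Euler genus of $G''$ is at most $2\gamma(U_d)$. By Lemma \ref{lem:tools}, the components of $G'$ have constructions of linear length, with $C\gamma(U_d)$ long moves in all.

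\emph{Gluing.} Let $U'$ be a small neighborhood of the union of $G'$, of $U_{d+1}$, and of the segments from the points of $U_{d+1}$ to their nearest vertices. Its components correspond to those of $G'$. For each component of $\Omega\cap U'$, add one edge between $G'$ and the net graph of $\Omega$, and extend it over that component by part 2 of Lemma \ref{lem:tools}.

The first edges are joins, except for one long move per independent cycle in the nerve of the cover by $\Omega$ and $U'$. The cohomology of this nerve is supported in $U_d$, so there are at most $\gamma(U_d)$ of them. Part 1 of Lemma \ref{lem:tools} concludes. \qed

\subsection{Cutting it off}

\begin{proposition}\label{prop:cut}
There is a universal $d_0$ such that, for $1\le d\le D-d_0$, some domain $\Omega$ contains $O_\tau\setminus U_{d+10}$, misses $U_{d+d_0}$, and has the following properties. Its boundary $\Sigma$ consists of spheres, spindles and tori. The geometry and the collars of $\Sigma$ are controlled by $K_w(D)$ and $m$. For all $\phi$,
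\begin{equation}\label{eq:trace}
-2\int_\Sigma H\phi^2\le\int_{\Omega\cap U_d}\bigl(4|\nabla\phi|^2+\phi^2\bigr).
\end{equation}
\end{proposition}

{\bf Proof.} Compose $-\tan$ with a slow affine function of a smoothed distance to $\cT$. This gives a function $h$ on a band inside $U_{d+10}\setminus U_{d+d_0}$. It goes from $+\infty$ to $-\infty$ and satisfies $|\nabla h|\le a(1+h^2)$, where $a$ is a small constant.

Let $\Omega$ minimize $\Area(\partial\Omega)-\int_\Omega h$, the integral being taken relative to a fixed domain \cite{GromovFour}, \cite[\S3]{CL}. We minimize in a finite regular manifold cover, where the smallest minimizer is invariant. Then $H=h$. The second variation and $R\ge-6$ give
\begin{equation}\label{eq:stab}
\int_\Sigma\bigl(|\nabla\phi|^2+K_\Sigma\phi^2\bigr)\ge\int_\Sigma(h^2/4-4)\phi^2 .
\end{equation}
Removing from $\Omega$ the superlevel sets of a function $f\ge0$ supported in the band gives
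\begin{equation}\label{eq:min}
\int_\Sigma f\le\int_\Omega(|\nabla f|+hf).
\end{equation}
Take $f=h_-\phi^2$ and use $4h_-|\phi\nabla\phi|\le4|\nabla\phi|^2+h_-^2\phi^2$. This proves \eqref{eq:trace}.

A surface on which $-\Delta+K_\Sigma\ge\lambda>0$ has radius at most $C/\sqrt\lambda$, by the Schoen--Yau estimate \cite[Lemma 16]{CL}. So if $|h|$ exceeds a universal constant at some point of a component, and $a$ is small, then $h$ varies by a factor at most 2 on that component. By \eqref{eq:stab}, it has $\chi>0$. The second variation with $\phi=1$ also bounds $|h|$ there in terms of the ambient curvature. The control of $\Sigma$ then follows from the regularity of almost minimizing boundaries.

Suppose that a component $\Sigma_0$ has negative orbifold Euler characteristic. Then $|h|\le C$ near $\Sigma_0$. By \eqref{eq:min}, its balls of radius $c\rho$ have area at most $Cw\rho^2$. Apply Guth's width theorem \cite{Guth} to the metric rescaled by $\rho^{-1}$. It gives an open cover of $\Sigma_0$ of multiplicity 2, by sets of diameter at most $r_1=c\rho/10$.

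By Gromov's vanishing theorem \cite{GromovVol}, one of these sets has non--amenable image in the orbifold fundamental group. The intrinsic balls $\mathcal B_r$ about one of its points therefore have $\chi\le-1/2$ for $r\ge r_1$, as $m\ge7$.

We use a radial test function, as in \cite{Cas}. If $L(r)$ is the length of $\partial\mathcal B_r$, the Fiala--Hartman inequality reads $\int_{\mathcal B_r}K_\Sigma\le2\pi\chi(\mathcal B_r)-L'(r)$. Let $\phi$ decrease smoothly from 1 at $r_1$ to 0 at $2r_1$. Two integrations by parts give
\[
\int_{\Sigma_0}\bigl(|\nabla\phi|^2+K_\Sigma\phi^2+4\phi^2\bigr)\le-\pi+Cr_1^{-2}\Area(\mathcal B_{2r_1})\le-\pi+Cw .
\]
This contradicts \eqref{eq:stab}. As there are no bad suborbifolds, only spheres, spindles and tori remain. \qed

\begin{lemma}\label{lem:cap}
Let $\Sigma$ be a sphere, spindle or torus of bounded geometry, and $\varepsilon>0$. It bounds a cap of bounded geometry and volume $O(\Area\Sigma)$ on which
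\[
\cY(g,\phi)\le\varepsilon\Area\Sigma-c'\int(|\nabla\phi|^2+\phi^2),\qquad c'>0.
\]
The constants depend on $\varepsilon$, $m$ and the geometry. For a torus, the slope can be taken in any non--zero class modulo 2, avoiding any given slope.
\end{lemma}

{\bf Proof.} Write the metric of $\Sigma$ as $\lambda^{-2}g_0$, with $g_0$ flat of systole 1, or round. In the round case, choose $g_0$ so that the area of $\Sigma$, lifted to $S^2$, has its center of mass at the origin.

Isothermal charts of definite size are univalent for $g_0$. This bounds $\lambda$ from above: by Koebe's theorem on a torus, and on a sphere because otherwise a tiny disc would cover all but a small cap. Koebe's distortion theorem then shows that $\lambda$ is Lipschitz for $g_0$, with the corresponding bounds on higher derivatives.

We fill $g_0$ by a model $V$ with $H\ge0$. In the round case, $V$ is a hemisphere or its quotient. For a torus, choose an allowed slope of length at most $C\Area(g_0)$. Take a disc of curvature $-y^{-2}$ and cone angle $2\pi/m$ with this perimeter, multiply it by $\mathbb R$, and divide by the appropriate screw motion. Then $\Vol V\le y\Area(g_0)$. In both cases
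\[
\cY(V,\psi)\le Cy^{-2}\Area(g_0)-\tfrac14\int(8|\nabla\psi|^2+\psi^6).
\]

Extend $\lambda$ smoothly to $V$, so that it is comparable to the minimum of 1 and of its value at the nearest boundary point plus the distance to that point. The metric $\lambda^{-2}g_V$ has bounded geometry and volume $O(\Area\Sigma+\Vol V)$. Take $y$ large and use conformal invariance. The last integral controls $\int(|\nabla\phi|^2+\phi^2)$ up to $O(\Area\Sigma)$, which gives the claim for $c'$ small. \qed

\subsection{Closing and reopening cusps}

We say that a modification has \emph{profit} $P$ if it lowers $\int\mathcal L(\min(s,0))$ by $P$. A corner where the two outward mean curvatures have non--negative sum can be smoothed with an arbitrarily small loss of profit per unit area \cite{Miao}.

Consider a flat torus $T$, a slope of length $\ell$, and $q\in\{1,m\}$. Then $T$ bounds a hyperbolic tube with this slope and cone angle $2\pi/q$. Its radius $r$, volume and mean curvature satisfy
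\begin{equation}\label{eq:tube}
\sinh r=q\ell/2\pi,\qquad \Vol=\tfrac12\Area(T)\tanh r,\qquad H=2\coth2r .
\end{equation}
A cusp corresponds to $r=\infty$. Replacing a tube or cusp by a tube of smaller radius thus creates a corner of the good sign, and the volume saved is a profit. Fix $\varepsilon_0>0$ much smaller than the Margulis constant.

\begin{lemma}\label{lem:cusp}
For $w$ small in terms of $m$, there are $L$ and $\eta>0$ with the following property. If $x\in\partial\cT$ and $|E|_{C^3}\le\eta$ on $B(x,L)$, one of two operations can be performed in this ball.
\begin{enumerate}
\item Cut along a torus and cap both sides, with slopes allowed by Proposition \ref{prop:top}. The profit is at least $c(m)>0$.
\item Replace a solid torus by another, with profit at least $m$. This preserves admissibility and $\|M(O)\|$, and increases $\beta$ by at most 3.
\end{enumerate}
The new geometry is bounded in terms of $m$ and $w$.
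\end{lemma}

{\bf Proof.} We start with an exact cusp, with metric $y^{-2}(g_T+dy^2)$ for $y\ge1$. Here $T$ is a flat torus or cylinder whose shortest loop $\alpha$ has length $\varepsilon_0$.

Suppose that $T$ is long, and remove the solid torus $\alpha\times[0,L_1]\times[1,y_1]$. Refill it along $\alpha$ with order $q$. Along the side $y=1$ we use the tube \eqref{eq:tube}, along $y=y_1$ a flat tube, and at the two ends fixed metrics. For $y_1$ large, the profit is at least $cL_1/m^2-C(m)$. We choose $L_1$ so that this exceeds $2m$.

We take $q=m$, unless $\alpha$ bounds a disc in the new exterior. The old solid torus provides the meridian, so $M(O)$ is unchanged. If $\alpha$ does bound a disc, we take $q=1$. The result is then a connected sum with $S^1\times S^2$.

If $T$ is too short for this, its diameter is bounded in terms of $m$, and it has allowed slopes of bounded length. Remove $T\times[1,y_2]$. Cap the side $y=1$ by \eqref{eq:tube} with $q=m$, and the other side by a flat solid torus of the same order. For $y_2$ large, the profit is bounded below.

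Now consider a complete hyperbolic orbifold whose isotropy groups are trivial or $\mathbb Z_m$, and a point with $\Vol B(x,1/2)=w/8$. By the Margulis lemma, $x$ lies in a cusp or a tube. Move outwards to the level whose shortest loop has length $\varepsilon_0$. It lies at a distance from $x$ bounded in terms of $w$. Its distance from the core tends to infinity as $w\to0$, so its collars approach those of an exact cusp.

Having fixed $w$, take $L$ large and $\eta$ small. By compactness, the given ball contains a region arbitrarily close to one of our two models. Making it exact loses an arbitrarily small profit. \qed

\begin{lemma}\label{lem:restart}
Let $O$ be admissible and everywhere thick, with $|E|_{C^3}\le\eta$ and $\eta$ small in terms of $m$. Then either $\Vol(O)\le C\|M(O)\|$, or one can replace a non--empty set of tubes around the singular locus by other tubes, with profit $P\ge c(m)\Vol(\text{tubes})$. The result is admissible, its geometry is bounded in terms of $m$ and $w$, $\|M(O)\|$ is unchanged, and $\beta$ increases by at most $CP/m$.
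\end{lemma}

{\bf Proof.} By the Margulis lemma, the singular components have disjoint tubes on whose boundaries $\alpha$ has length $\varepsilon_0$. Using Fermi coordinates, we make them exactly hyperbolic at a negligible loss.

Suppose that all meridians have length at least $m\varepsilon_0/2$, and fill along them by \eqref{eq:tube} with $q=1$. As $m$ is large, the old and new collars are both close to a cusp. Interpolating gives a metric of pinched negative curvature on $M(O)$, as in the Gromov--Thurston $2\pi$ theorem. Its volume is comparable to $\Vol(O)$ and is at most $C\|M(O)\|$ \cite{GromovVol}.

Otherwise, refill one tube along a shorter meridian, with $q=1$. By \eqref{eq:tube}, the profit is at least $c\Area/m^2$. Other slopes $\alpha$ may now bound discs. Each such component splits a solid torus summand off the exterior, and we refill it with $q=1$ as follows.

If its torus has area at most $m\varepsilon_0^2/4$, there is a slope dual to $\alpha$ of length at most $m\varepsilon_0/2$. Filling along it has profit at least $c\Area/m^2$ and deletes the summand. If the area is larger, fill along $\alpha$. The profit is at least $c\Area\ge cm$, and the summand becomes $S^1\times S^2$. Neither operation creates new discs. \qed

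\section{Decreasing the volume}\label{sec:round}

The constants are chosen in the following order: small universal $\nu_0$ and $\tau$; then $m$; then $w$, $L$ and $\eta\le\tau$; then $\kappa$, $D$, $\delta$ and $K$ below. We write $a\lesssim b$ for $a\le C(m)b$.

\begin{definition}
A \emph{state} is an admissible orbifold with a metric of $K$--bounded geometry and $s\ge0$, together with a function $\nu\ge0$ called the \emph{wear}. A point is \emph{worn} if $\nu\ge\nu_0$. On the unit ball about any other point, we require $s=0$ and $|E|\le1/20$.
\end{definition}

\subsection{A round}

A round replaces a state $O$ by finitely many states.

\paragraph{Step 1: flow.} Run the flow of Proposition \ref{prop:per}. Let $A\subset O_\tau$ be the $3L$--neighborhood of the points which are not thick or have $|E|_{C^3}>\eta$. Let $B\subset O$ consist of the worn points, and of those whose trajectory meets a surgery, reaches $|E|>1/10$, or ends in $A$.

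If $B$ is empty, apply Lemma \ref{lem:restart} to $O_\tau$. In its first case, the round is \emph{terminal} and produces no state. In its second case, let $A$ and $B$ be the unit neighborhood of the tubes to be replaced. In a non--terminal round, we now pass to the stopped metric $\hat g$. It agrees with $g(\tau)$ on $A$.

\paragraph{Step 2: cut.} Take a maximal $3L$--separated subset of $\partial\cT$, with $n$ points. Set $F(d)=\Vol U_d+\gamma(U_d)$. The band $U_{2L}\setminus U_{2L+d_0}$ has bounded geometry and lies at bounded distance from these points. Hence $F(2L)-F(2L+d_0)\le C(m)n$, with a constant independent of $K$ and $D$. Given $\kappa=\kappa(m)>0$, there is thus a $d\ge2L$, with $d+d_0\le D(m)$, such that
\begin{equation}\label{eq:band}
F(d)-F(d+d_0)\le\frac{F(d+d_0)+\kappa n}{m}.
\end{equation}
Indeed, a failure at $d=2L$ gives $F(2L)\le C(m)n$. Each further failure divides $F$ by $1+1/m$, and requires $F\ge\kappa n/m$.

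Cut out the domain $\Omega$ of Proposition \ref{prop:cut} for this $d$. Apply Lemma \ref{lem:cusp} at each of the $n$ points where it is available, making the torus cuts first. Keep the resulting pieces of $\Omega$ which have volume at least $m$, and call $W$ the union of the other pieces and of $O_\tau\setminus\Omega$.

Cap the kept pieces by Lemmas \ref{lem:cap} and \ref{lem:cusp}, and replace the solid tori selected in Lemmas \ref{lem:cusp} and \ref{lem:restart}. Smoothing the corners gives a metric $g'$. Let $P$ be the total profit.

Surgery caps can be shrunk to points, so all cuts of the round form a single disjoint system in $O$. Proposition \ref{prop:top} provides the slopes, the meridians and a number $\Gamma$. Both $b(|O|)-b(|O_\tau|)$ and $\gamma(U_{d+d_0})$ are at most $\Gamma$.

\paragraph{Step 3: correct.} Let $0\le f\le a\delta$ be a smooth function equal to $a\delta$ on $[0,\delta]$ and to 0 on $[2\delta,\infty)$, where $a=\sup|R(g')|+7$. Solve
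\begin{equation}\label{eq:yam}
-8\Delta u+R(g')u+6u^5=f(u).
\end{equation}
The constant $\delta$ is a subsolution and large constants are supersolutions, so there is a solution $u\ge\delta$. The new metric is $u^4g'$. It has $s\ge0$, with equality where $u\ge2\delta$.

The geometry of $g'$ is controlled by $K_w(D)$ on $A$ and the caps, and by $w$ elsewhere. The bounds on $g'$, on $u$, and the choice of $\delta$ below are therefore independent of $K$. We choose $K=K(m)$ so that the new metric has $K$--bounded geometry.

\paragraph{Step 4: wear.} Reset $\nu$ to zero on what comes from $B_5$; those points are \emph{refreshed}. Then add everywhere
\[
\omega(x)=\sigma(x)^{1/4}+\min\bigl(1,\|u-1\|_{C^2(B(x,3))}\bigr).
\]
Finally set $\nu=1$ within distance 4 of $A$ and of the new caps and tubes.

The result is a collection of states. Indeed, we claim that an unworn point $x$ has $s=0$ and $|E|\le\eta+C\nu(x)$ on the ball of radius $2-C\nu(x)$. At a refreshed point away from $A$, the metric $\hat g$ has $|E|\le\eta$. At other points, the maximum principle shows that flowing for a time $O(\sigma)$ raises the supremum of $|E|$ by $O(\sigma^{1/4})$, on a ball smaller by $\sigma^{1/4}$. Stopping and correcting add $O(\omega)$. This proves the claim, and we take $\nu_0$ small.

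\subsection{The gain of a round}

The \emph{gain} of a round is
\[
\Delta=\Vol(O)-\Vol(\text{new states})+\Gamma/m ,
\]
with $\Gamma=0$ in a terminal round.

\begin{proposition}\label{prop:gain}
In a non--terminal round,
\[
\Delta\ge c\Bigl(\Lambda+\Vol W+P+\kappa n+\int(u^2-1)^2\Bigr),
\]
where the integral excludes the caps of $\Sigma$. Moreover $\Vol A\lesssim\Delta$.
\end{proposition}

{\bf Proof.} Consider one of the $n$ points. If Lemma \ref{lem:cusp} applies, it contributes a definite amount to $P$ or to $\Vol W$. Otherwise $|E|_{C^3}>\eta$ somewhere in its ball. By part 3 of Proposition \ref{prop:per} and the local estimate \eqref{eq:bern}, $s$ is then bounded below on a parabolic neighborhood of definite size. If the point is on a surgery cap, we use the adjacent neck. For a suitable $\kappa$, independent of $K$ and $D$, we get
\[
\Lambda+\Vol W+P\ge\kappa n .
\]

We now bound $\cY(g',\phi)$. Inequality \eqref{eq:trace} absorbs the boundary term of $\Omega$. It uses half of the gradient term, and amounts to taking $e=-1$ in \eqref{eq:point} on $\Omega\cap U_d$. Elsewhere we take $e=\zeta\hat s$, or $e=\min(s,0)$ in the modified regions.

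The area of $\Sigma$ is at most $C(m)n$. By Lemma \ref{lem:cap}, its caps contribute an arbitrarily small multiple of $n$. Smoothing the corners along $\Sigma$ changes $\cY$ by an arbitrarily small multiple of $\int(|\nabla\phi|^2+\phi^2)$ over their neighborhood, and this is absorbed too. Proposition \ref{prop:stop} gives
\[
\cY(g',\phi)\le\Vol(O)-\frac\Lambda2-\Vol W-P+\Vol(U_d\setminus U_{d+d_0})+\frac{\kappa n}m-\frac14\int(\phi^2-1)^2 .
\]
By \eqref{eq:band}, the band has volume at most $(\Vol W+\Gamma+\kappa n)/m$.

Multiplying \eqref{eq:yam} by $u$ shows that the new volume is at most $\cY(g',u)+a\delta^2\Vol\{u\le2\delta\}$. For $\delta$ small, the last term is at most $\kappa n/m+\frac18\int(u^2-1)^2$. This proves the inequality.

A point which is not thick is in $W$, or at bounded distance from one of the $n$ points. A point with $|E|_{C^3}>\eta$ is near a definite loss of volume, by \eqref{eq:bern} or because of a surgery. The tubes of Lemma \ref{lem:restart} have volume $\lesssim P$. Hence $\Vol A\lesssim\Delta$. \qed

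\begin{proposition}\label{prop:wear}
Let $v=\Vol B_{20}$. For any finite sequence of rounds starting from a state of volume $V_0$ which is entirely worn,
\[
\sum v\lesssim V_0+\sum\Delta .
\]
\end{proposition}

{\bf Proof.} If the trajectory of an unworn point reaches $|E|=1/10$, this takes a definite time. By \eqref{eq:bern}, a definite volume is then lost nearby. Together with $\Vol A\lesssim\Delta$, this shows that the unworn points of $B$ contribute $\lesssim\Delta$ to $v$.

We next bound the wear produced by a round. Outside $B$, volume grows at most like $e^{3r}$. Hence $\int\sigma^{1/4}\le C\tau^{1/4}v$, with $C$ universal. Multiplying \eqref{eq:yam} by the sign of $u-1$ gives
\[
6\int u|u^4-1|\le\int|R(g')+6|\,u .
\]
The set where $|u-1|\ge1/2$ has volume $\lesssim\Delta$. With Proposition \ref{prop:stop}, we get $\int|u-1|\le C\int\sigma^{3/4}+C(m)\Delta$.

Away from $A$, Harnack's inequality and Schauder estimates apply to \eqref{eq:yam}. They bound the second term of $\omega$ by $C$ times the sum of $\sigma^{3/4}$ and a local average of $|u-1|$. Therefore
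\begin{equation}\label{eq:wear}
\int\tilde\omega\le C\tau^{1/4}v+C(m)\Delta ,
\end{equation}
where $\tilde\omega$ is defined like $\omega$ with balls of radius 5.

Call a point exceptional if it is within distance 4 of $A$ or of the new caps and tubes, or if the second term of $\omega$ exceeds $\nu_0$. The same estimates show that the 50--neighborhood of such points has volume $\lesssim\Delta$.

Among the other worn points of a state, take a maximal 2--separated set. Curvature is universally bounded around them, so their contribution to the next $v$ is at most $C\sum_x\Vol B(x,1/2)$. Each such $x$ has accumulated a wear $\nu_0$ since it was last refreshed. Hence $\nu_0\Vol B(x,1/2)$ is at most $C$ times the integral of $\tilde\omega$ over this ball and those rounds.

These regions of space and time are disjoint, because $B(x,5)$ is refreshed in the next round. Summing \eqref{eq:wear},
\[
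\sum v\le C(m)\Bigl(V_0+\sum\Delta\Bigr)+C\nu_0^{-1}\tau^{1/4}\sum v .
\]
We choose $\tau$ so that the last coefficient is at most $1/2$. \qed

\subsection{The graphs behind the states}

Each state carries a reference metric, initially equal to its metric. After a round, we set it equal to the new metric at the refreshed and worn points. We keep it unchanged outside their unit neighborhood and interpolate in between. Since unworn points have moved by $O(\nu_0)$, it is always 2--bi--Lipschitz to the metric. The \emph{graph of the state} is its net graph, the net being changed only near those points.

\begin{proposition}\label{prop:back}
In a non--terminal round, the graph of $O$ is obtained from separate constructions of the graphs of the new states, with at most $C(\Gamma+\Delta/m)$ long moves. The number of moves and joins is $\lesssim v+\Delta+v'$, where $v'$ is the sum of $v$ over the next rounds of the new states.
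\end{proposition}

{\bf Proof.} All changes take place in a region of volume $\lesssim v+\Delta+v'$. Part 1 of Lemma \ref{lem:tools} undoes the conformal correction, the replacements of solid tori and the caps. A discarded piece of $\Omega$ has bounded size, so its graph is built by $\lesssim1$ local moves.

Each torus of Lemma \ref{lem:cusp} has bounded size. It is reglued by one edge followed by local moves, and at most $\Gamma$ of these edges are long moves rather than joins. Proposition \ref{prop:planar} then restores $O_\tau$. By \eqref{eq:band} and Proposition \ref{prop:gain}, its number of long moves is at most $C\gamma(U_d)\le C(\Gamma+\Delta/m)$.

It remains to undo the flow on $B_{10}$. Fix a curvature threshold in the range of canonical neighborhoods, well below that of the surgeries made before time $\tau$. At each time, the region above it is covered by disjoint tubes, capped tubes and closed components. Take the net graph of the rest, with one edge for each tube.

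Divide $[0,\tau]$ into $\lesssim1$ intervals on which the curvature of the rest at most doubles. Consecutive graphs, and those before and after the last surgery, differ in three ways. There is a bounded distortion. There are pieces of tubes crossing the threshold, which are coarsely paths or cycles, and are made by attaching leaves and subdividing edges. Finally there are the edges of the tubes which have been cut. The first two differences cost $\lesssim v$ local moves. The cut edges are joins, except for at most $b(|O|)-b(|O_\tau|)\le\Gamma$ of them in all. \qed

\section{Enumeration}\label{sec:enum}

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is $\varepsilon'>0$ such that, for $N$ large, there are at most $N^{\varepsilon N}$ triangulations with $N$ tetrahedra of closed 3--manifolds $M$ with
\[
b_1(M;\mathbb Z_2)+\|M\|\le\varepsilon'N .
\]
In particular, every closed 3--manifold has at most $N^{o(N)}$ triangulations with $N$ tetrahedra.
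\end{theorem}

{\bf Proof.} We may assume that $M$ is orientable. Indeed, the orientation cover at most doubles $N$, $b_1$ and $\|M\|$, and it has at most $48N$ automorphisms.

\emph{The initial state.} Consider the handle decomposition dual to the triangulation. Give its 0--handles and 1--handles fixed shapes. For a 2--handle, use an interval times a hyperbolic disc, whose perimeter is proportional to the degree of the dual edge. The remaining boundary consists of spheres of bounded geometry and total area $O(N)$. Fill them by Lemma \ref{lem:cap}.

After smoothing and rescaling, we get a metric with $s\ge0$, universally bounded geometry and volume $V_0\le CN$. We declare all points worn. The dual graph is obtained from the graph of this state by $O(N)$ local moves.

\emph{The total gain.} Perform rounds as long as there are states. At any stage, let $\Theta=V_0+\sum\Gamma/m$. It equals $\sum\Delta$ plus the volume of the current states.

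The states form a genealogical tree, and the sum of $(p-1)_+$ over the rounds is less than its number of leaves. A kept piece had volume at least $m$. So either the resulting state has volume at least $cm$, or it contributed $cm$ to the gain at its birth, by Proposition \ref{prop:gain}. A round which produces no state gains the whole volume. There are therefore at most $1+C\Theta/m$ leaves.

Proposition \ref{prop:top} and Lemmas \ref{lem:cusp} and \ref{lem:restart} now give
\[
\sum\Gamma\le3b(M)+C\Theta/m .
\]
As $m$ is large and $b(M)\le N+1$, it follows that
\[
\sum\Delta\le\Theta\le CN,\qquad \sum\Gamma\le C\bigl(b(M)+N/m\bigr).
\]
By Proposition \ref{prop:wear}, $\sum v\lesssim N$. Each non--terminal round has $v\ge1/K$, so the process ends.

\emph{The construction.} The states with a terminal round have total volume at most $C\|M\|$. We build their graphs edge by edge, and read all other rounds backwards using Proposition \ref{prop:back}. This constructs the dual graph with degrees $\lesssim1$, length $\lesssim N$, and at most
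\[
k=C\bigl(b(M)+N/m\bigr)+C(m)\|M\|
\]
long moves. Choose $m$, and then $\varepsilon'$, so that $k\le\varepsilon N/4$. By Lemma \ref{lem:count}, there are at most $N^{\varepsilon N/2+o(N)}$ such graphs. Each comes from at most $C^N$ triangulations. \qed

\section{Conclusion}

We have shown that the factorial growth of three--dimensional triangulations requires an extensive amount of topology. By \cite{CP}, there are $N^{N/6+o(N)}$ colored triangulations of orientable 3--manifolds with $N$ tetrahedra, for $N$ even. A uniform one is thus a sphere with probability $N^{-N/6+o(N)}$, and with high probability $b_1(M;\mathbb Z_2)+\|M\|$ is proportional to $N$. The bound \eqref{eq:main} also applies to gluings of octahedra, or of any other building blocks, which form a given manifold, whatever their number of edges.

The exponential bound remains open. For the sphere, the long moves of our construction come from the quantity $\beta$, which increases when a long cusp is closed or refilled. In particular we add a summand $S^1\times S^2$ whenever a singular locus would create a bad suborbifold, because the theory of \cite{KLorb} excludes them. A Ricci flow with surgery allowing such suborbifolds would be a natural first step towards removing the long moves altogether.

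\end{document}
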